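\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
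\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Smooth limits of surfaces of prime degree.]{Smooth limits with Picard number one of surfaces of prime degree.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14D06, 14J70; Secondary 14J29, 14R20.}
\keywords{Limits of hypersurfaces, degenerations of projective space, locally nilpotent derivations}

\begin{abstract}
We prove that a smooth complex projective surface of Picard number one which is a limit of surfaces of prime degree $p$ in $\PP^3$ is itself a surface of degree $p$ in $\PP^3$. This settles, in every prime degree, the two-dimensional form of a question of Mori, under the hypothesis on the Picard group that is automatic in higher dimensions.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the behavior of hypersurfaces under smooth specialization. A variety $X$ is called a smooth limit of hypersurfaces of degree $d$ if it is a fiber of a smooth projective family over a curve whose general fiber is a hypersurface of degree $d$ in $\PP^{n+1}$. We ask when $X$ has to be a hypersurface too.

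Mori observed that hypersurfaces of composite degree $km$ specialize smoothly to $m$-fold covers of hypersurfaces of degree $k$. He asked whether, for $n\geq 3$, every smooth limit of hypersurfaces of prime degree is a hypersurface~\cite[p.~642]{Mo75}. The answer is yes in degrees $2$ and $3$. Ottem and Schreieder~\cite{OS20} proved it for quintics of any dimension $n\geq 3$ and for septic threefolds, and theirs is the work closest to ours. As they explain, the difficulty is that the limit of $\cO(1)$ may have base points. They deal with this by examining the possible images of the associated rational map, which can be done in low degree.

In dimensions one and two the statement is false as it stands. Griffin~\cite{Gr85} specialized plane quintics to hyperelliptic curves. DeVleming and Stapleton~\cite{DS24} found non-planar limits in every degree that is a Markov number greater than $2$. Horikawa~\cite{Ho75} found smooth limits of quintic surfaces which are not quintics. For an example with complete intersection surfaces of type $(3,7)$ see~\cite{DLT26}.

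What distinguishes the range $n\geq 3$ is the Lefschetz theorem, which forces every smooth limit to have Picard number one. The arguments of~\cite{OS20} rest on this fact, and Horikawa's limits have larger Picard number. The natural form of Mori's question for surfaces is therefore whether a smooth limit \emph{with Picard number one} of surfaces of prime degree in $\PP^3$ is a surface in $\PP^3$. We show that this is so for all primes. No assumption is made on the base locus or on the Hilbert function of the limit.

Here is an outline of the contents. Let $X$ be such a limit, of prime degree $p$.

In section 3 we embed $X$ as an ample Cartier divisor in a degeneration $Y$ of $\PP^3$ which is not a cone over $X$ (Theorem~\ref{ambient}). The idea of degenerating the ambient space together with the hypersurface is used in~\cite{Ha04}, \cite{DeV22} and~\cite{DS24}. In those papers the limit of the ambient space has mild singularities and the limit of the hypersurface may change. We keep $X$ and allow $Y$ to have arbitrary isolated normal singularities. The hypothesis on the Picard number gives $\Cl(Y)\cong\ZZ$, so the Cox ring $B$ of $Y$ is a graded factorial ring. In it $X$ is defined by an element $w$ of degree $p$.

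In section 4 we show that, unless $X$ is a surface in $\PP^3$, the ring $B$ has a locally nilpotent derivation $\delta$ of degree $-k\leq -2$ which kills the limits of the linear forms. Its orbits define a rational map from $Y$ to a surface $Z$. The general orbit meets $X$ in $m\geq 1$ points.

In section 5 we prove that the orbits do not break into several components over the generic point of a curve in $Z$. The reason is that a reducible fiber would give a nonzero period on a limit of affine planes.

In section 6 we prove that none of the $m$ points is lost to a base point over such a curve. This comes from a divisibility argument in the lattice of exceptional curves (Lemma~\ref{lattice}). The two facts together show that $\delta^m w$ is constant, so $p=mk$, and this contradicts the choice of $Y$. We obtain the following.

\begin{theorem}\label{main}
Let $f\colon \cX\rightarrow T$ be a smooth projective morphism onto an irreducible complex variety. Suppose that some fiber of $f$ is isomorphic to a surface of prime degree $p$ in $\PP^3$. Then every fiber of $f$ with Picard number one is isomorphic to a surface of degree $p$ in $\PP^3$.
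\end{theorem}

In other words, in prime degree all the smooth limits that leave $\PP^3$ lie in the Noether--Lefschetz locus. Section 7 contains examples which show that neither the primality of the degree nor the hypothesis on the Picard number can be dropped.

Mori's original question, for $n\geq 3$, is not settled here. The constructions of section 3 do not depend on the dimension in an essential way, but the later arguments do. In higher dimensions the limit linear system might contract a divisor without mapping it to a point, and I do not know a substitute for Lemma~\ref{lattice}.

\section{Terminology-Notation.}

We work over $\CC$. For a normal variety $Y$ we write $Y^{\circ}$ for its smooth locus, and we identify $\Cl(Y)$ with $\Pic(Y^{\circ})$. Line bundles are written additively when they are regarded as divisor classes. The part of degree $l$ of a graded ring $S$ is $S_l$.

A derivation $\delta$ of a ring $B$ is locally nilpotent if every element is killed by a power of $\delta$. For $b\neq 0$, $\deg_{\delta}b$ is the largest $n$ such that $\delta^n b\neq 0$. A homogeneous derivation of negative degree of a nonnegatively graded ring is locally nilpotent.

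Apart from Kodaira vanishing and the Hodge index theorem, the known results that we use most are the following.

\begin{proposition}[{\cite[Chapter 1]{Fre17}}]\label{lnd}
Let $\delta\neq 0$ be a locally nilpotent derivation of a domain $B\supset\mathbb{Q}$ and let $A=\ker\delta$.
\begin{enumerate}
\item Every factor in $B$ of a nonzero element of $A$ lies in $A$, and $A=B\cap\Frac A$.
\item There is $z\in B$ such that $a=\delta z$ is a nonzero element of $A$. For any such $z$, $B[1/a]$ is the polynomial ring $A[1/a][z]$, and $\deg_{\delta}$ is the degree in $z$.
\end{enumerate}
\end{proposition}

\begin{theorem}[Zariski~\cite{Za54}]\label{zariski}
Let $B$ be a normal domain of finite type over a field $F$ of characteristic zero. Let $F\subset F'\subset\Frac B$ be a subfield of transcendence degree at most two over $F$. Then $B\cap F'$ is of finite type over $F$.
\end{theorem}

\begin{theorem}[{\cite[Chapter 3, \S 1.4]{Mi01}}]\label{fibers}
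Let $U\rightarrow\Gamma$ be a surjective morphism from a smooth affine surface to a smooth curve, with general fiber $\AAA^1$. Then every fiber, with its reduced structure, is a disjoint union of affine lines.
\end{theorem}

Until the proof of Theorem~\ref{main} at the end of section 6 we work in the following situation.

\begin{setting}\label{setting}
Let $O$ be the local ring of a smooth curve at a closed point, with uniformizer $t$ and fraction field $K$. Let $\cX\rightarrow\Spec O$ be smooth and projective. We assume that the generic fiber is a surface $(g=0)\subset\PP^3_K$ of prime degree $p\geq 5$, and that the special fiber $X$ has Picard number one.
\end{setting}

Since $\cX$ is regular and $X$ is an irreducible principal divisor, $\Pic(\cX)=\Pic(\cX_K)$. Let $\cL$ be the extension of $\cO(1)$ and put $L=\cL|_X$. Then
\[
L^2=p,\qquad K_X\sim(p-4)L,\qquad h^0(X,L)\geq 4.
\]
The surface $X$ is diffeomorphic to a surface in $\PP^3$, hence simply connected, so $\Pic(X)\cong\ZZ$. As $p$ is squarefree, $L$ is the ample generator. In particular $X$ is of general type. Kodaira vanishing and $H^1(X,\cO_X)=0$ give
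\begin{equation}\label{vanishing}
H^1(X,L^{\otimes pl})=0\qquad\text{for all } l\in\ZZ.
\end{equation}

We choose the coordinates $x_0,\dots,x_3$ of $\PP^3_K$ to be an $O$-basis of $H^0(\cX,\cL)$, and we scale $g$ so that $g\in O[x_0,\dots,x_3]$. Let $V$ be the $\CC$-span of $x_0,\dots,x_3$. Then $V$ injects into $H^0(X,L)$.

\section{An ambient degeneration of $\PP^3$.}

Consider the graded rings
\[
P=\bigoplus_{l\geq 0}K[x_0,\dots,x_3]_{pl},\qquad
\cR=\bigoplus_{l\geq 0}H^0(\cX,\cL^{\otimes pl}),\qquad
R=\bigoplus_{l\geq 0}H^0(X,L^{\otimes pl}),
\]
all graded by $l$, so that $g\in P_1$. The $O$-algebra $\cR$ is flat and finitely generated, and $\cR\otimes_O K=P/(g)$. By~(\ref{vanishing}), $\cR/t\cR=R$, which is a normal domain.

\begin{theorem}\label{ambient}
There are an extension $O'=O[\varpi]$ with $\varpi^e=t$ and fraction field $K'$, a finitely generated graded $O'$-subalgebra $S\subset P\otimes_K K'$ with $S[1/\varpi]=P\otimes_K K'$, and a scalar multiple $w\in S_1$ of $g$, with the following properties. Put $\bar S=S/\varpi S$, $\cY=\Proj S$ and $Y=\Proj\bar S$.
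\begin{enumerate}
\item $Y$ is a normal threefold with finitely many singular points, and $(w=0)\subset Y$ is an ample Cartier divisor isomorphic to $X$ and contained in $Y^{\circ}$.
\item $S_1$ contains all monomials of degree $p$ in $x_0,\dots,x_3$.
\item The restriction map $\Cl(Y)\rightarrow\Pic(X)$ is an isomorphism. Denote the generator again by $L$. Then $X\sim pL$, $K_Y\sim-4L$, and $V$ embeds in $H^0(Y^{\circ},L)$. Moreover
\[
\bar S=\bigoplus_{l\geq 0}H^0(Y^{\circ},L^{\otimes pl}),
\]
compatibly with \textup{(2)}, and $\dim\bar S_l=\binom{pl+3}{3}$.
\item $\bar S$ has no $\CC$-derivation $\partial$ of degree $-1$ with $\partial w=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The cone over $X$ satisfies (1), (2) and (3). It arises from the classical construction of sweeping out the cone~\cite{Pi74}. The point of the theorem is (4), which we obtain by a minimization in the spirit of~\cite{La75}.
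\end{remark}

Fix homogeneous generators $a_1,\dots,a_s$ of positive degree of the $O$-algebra $\cR$. Fix also finitely many homogeneous generators $\rho_{\alpha}\in O[z_1,\dots,z_s]$ of the ideal of relations among them. Let $J$ be the largest degree of a $\rho_{\alpha}$ and put $e=J!$. We normalize the valuation of $K'$ by $\val(t)=1$. The valuation of a polynomial is the least valuation of its coefficients.

Let $u_1,\dots,u_s\in P$ be homogeneous lifts of $a_1,\dots,a_s$. Then $P=K[u,g]$ and $\rho_{\alpha}(u)\in gP$. So there are homogeneous polynomials $\rho_{\alpha j}\in K[z]$ such that
\begin{equation}\label{presentation}
\rho_{\alpha}(u)=\sum_{j=1}^{J}g^j\rho_{\alpha j}(u).
\end{equation}

\begin{definition}
A number $c\in\frac1e\ZZ$ is admissible if the $u_i$ and the $\rho_{\alpha j}$ can be chosen so that $\val(\rho_{\alpha j})\geq-jc$ for all $\alpha$ and $j$. Given such a choice, we put
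\[
w=t^{-c}g,\qquad S=O'[u_1,\dots,u_s,w]\subset P\otimes_K K'.
\]
\end{definition}

Every sufficiently large $c\in\frac1e\ZZ$ is admissible.

\begin{lemma}\label{admissible}
If $c$ is admissible, then $S$ and $w$ satisfy \textup{(1)}, \textup{(2)} and \textup{(3)} of Theorem~\ref{ambient}, and $c\geq 0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We prove (1). Put $\cR'=\cR\otimes_O O'$. Reduction modulo $g$ gives a surjection $S/wS\rightarrow\cR'$. By~(\ref{presentation}) we have $\rho_{\alpha}(u)\in wS$, so $a_i\mapsto u_i$ defines an inverse. Hence $S/wS=\cR'$.

Suppose that $wa=\varpi b$ with $a,b\in S$. Since $\cR'$ has no $\varpi$-torsion, $b\in wS$, and therefore $a\in\varpi S$. Thus
\begin{equation}\label{regular}
wS\cap\varpi S=\varpi wS,
\end{equation}
and $w$ is a nonzerodivisor of $\bar S$ with $\bar S/w\bar S=R$. A Noetherian local ring is normal if its quotient by a nonzerodivisor in the maximal ideal is normal~\cite[5.12.7]{EGA}. We apply this at the homogeneous maximal ideals. Because the rings are graded, it follows that $\bar S$ and $S$ are normal domains.

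So $\cY$ is flat and projective over $O'$, its generic fiber is $\PP^3_{K'}$, and the subscheme $w=0$ is $\cX'=\cX\otimes_O O'$. Given a point of $X$, there are $a\in S_l$ and $b\in S_{l+1}$ which do not vanish at it, because $L$ is an ample line bundle. Then $wa/b$ is a local equation of $\cX'$. Hence $\cO_{\cY}(1)\cong\cO_{\cY}(\cX')$ is invertible, and $X$ is an ample Cartier divisor on $Y$. Since $X$ is smooth, $Y$ is smooth along $X$. The singular locus of $Y$ misses an ample divisor, so it is finite. The complement $\cY^{\circ}$ of this finite set in $\cY$ is smooth over $O'$.

\textbf{Step 2.} We prove (2) and $c\geq 0$. Let $0\neq x\in V$ and let $\cH_x\subset\cY$ be the closure of the plane $x=0$. Choose $n\in\ZZ$ such that $\varpi^nx^p\in S_1\setminus\varpi S_1$. The divisor of this section of $\cO_{\cY}(1)$ is $p\cH_x$. The image of $x^p$ in $\cR'$ is not divisible by $\varpi$, so $n\geq 0$. If $n>0$, the image of $\varpi^nx^p$ in $\bar S_1$ is a nonzero element of $\ker(\bar S_1\rightarrow R_1)=\CC w$. Then $X=p\,\cH_x|_{Y^{\circ}}$ as Cartier divisors on $Y^{\circ}$, which is impossible because $X$ is reduced. So $n=0$.

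The powers $x^p$, $x\in V$, span the forms of degree $p$ over $\CC$. This gives (2). It also gives $t^cw=g\in S_1$. As $w\notin\varpi S$, we get $c\geq 0$.

\textbf{Step 3.} We prove (3). The line bundle $\mathcal{M}=\cO_{\cY^{\circ}}(\cH_{x_0})$ agrees with $\cL$ on the generic fiber of $\cX'$, so $\mathcal{M}|_X\cong L$. Hence $\Cl(Y)\rightarrow\Pic(X)$ is surjective.

Let $\mathcal{F}$ be a reflexive sheaf of rank one on $Y$ with $\mathcal{F}|_X\cong\cO_X$. There are exact sequences
\[
0\rightarrow\mathcal{F}(-(j+1)X)\rightarrow\mathcal{F}(-jX)\rightarrow L^{\otimes(-pj)}\rightarrow 0.
\]
The sheaf $\mathcal{F}$ has depth at least two at closed points. So $H^1(\mathcal{F}(-jX))=0$ for $j\gg 0$, by the lemma of Enriques, Severi and Zariski. By~(\ref{vanishing}) and descending induction, $H^1(\mathcal{F}(-X))=0$. Hence $\mathcal{F}$ has a section with no zeros on $X$. Its divisor is empty because $X$ is ample, so $\mathcal{F}\cong\cO_Y$. Thus $\Cl(Y)\cong\Pic(X)$. It follows that $X\sim pL$, and adjunction gives $K_Y\sim-4L$.

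For $0\neq x\in V$ the function $x/x_0$ has divisor $\cH_x-\cH_{x_0}$, by Step 2. So $x$ defines a section of $\mathcal{M}$ whose restriction to $Y^{\circ}$ is nonzero. This embeds $V$ in $H^0(Y^{\circ},L)$. The section $x_0^p$ identifies $\mathcal{M}^{\otimes p}$ with $\cO_{\cY^{\circ}}(1)$. Finally, $\bar S[1/w]=\cO(Y\setminus X)[w^{\pm1}]$, and $\bar S$ consists of the elements of this ring with no pole along the prime element $w$. Therefore $\bar S_l=H^0(Y,\cO_Y(l))$. By flatness its dimension is $\dim_K P_l=\binom{pl+3}{3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ambient}]
By Lemma~\ref{admissible} there is a least admissible number $c$. It remains to prove (4) for the corresponding $S$ and $w$. Suppose that a derivation $\partial$ as in (4) exists.

The Galois group $\mu_e$ of $K'/K$ fixes the $u_i$ and acts on $w$ through a character $\chi$. So it acts on $S$ and on $\bar S$, and it acts trivially on $\bar S/w\bar S=R$. We replace $\partial$ by
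\[
\frac1e\sum_{\zeta\in\mu_e}\chi(\zeta)\,\zeta\circ\partial\circ\zeta^{-1}.
\]
Then we still have $\partial w=1$, and $\ker\partial$ is stable under $\mu_e$. By Proposition~\ref{lnd}, $\bar S=(\ker\partial)[w]$. Hence $\ker\partial\rightarrow R$ is an equivariant isomorphism, and $\mu_e$ fixes $\ker\partial$ pointwise.

The element of $\ker\partial$ lying over $a_i$ differs from the class of $u_i$ by an invariant element of $w\bar S$. We lift this difference to an invariant element of $wS$ and add it to $u_i$. In this way we get homogeneous elements $u_i'\in S\cap P$ which lift the $a_i$ and whose classes in $\bar S$ lie in $\ker\partial$. Since $u_i'\equiv u_i$ modulo $wS$, induction on the degree gives $S=O'[u',w]$.

The class of $\rho_{\alpha}(u')$ in $\bar S$ lies in $\ker\partial\cap w\bar S=0$. By~(\ref{regular}), $\rho_{\alpha}(u')\in\varpi wS$. Therefore
\[
\rho_{\alpha}(u')=\sum_{j=1}^{J}g^j\rho'_{\alpha j}(u'),\qquad \rho'_{\alpha j}\in K'[z],\quad \val(\rho'_{\alpha j})>-jc.
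\]
After averaging over $\mu_e$ we may assume that $\rho'_{\alpha j}\in K[z]$. If $\rho'_{\alpha j}\neq 0$, then $-\val(\rho'_{\alpha j})/j$ lies in $\frac1e\ZZ$ and is less than $c$. So $c-\frac1e$ is admissible, a contradiction.
\end{proof}

\section{A derivation of the Cox ring.}

From now on $Y$ is as in Theorem~\ref{ambient}. Put
\[
B=\bigoplus_{l\geq 0}H^0(Y^{\circ},L^{\otimes l}).
\]
Then $V\subset B_1$, $w\in B_p$, and $\bar S$ is the $p$-th Veronese subring of $B$. Since $\Cl(Y)=\ZZ L$, the prime divisors of $Y$ correspond to the homogeneous prime elements of $B$, taken up to scalars. We write $D_v$ for the divisor of a homogeneous prime $v$. An effective divisor of class $L$ is reduced and irreducible, so every nonzero element of $V$ is prime.

\begin{lemma}\label{ufd}
$B$ is a finitely generated factorial $\CC$-algebra of dimension four. The elements $x_0,x_1,x_2$ of $B$ are algebraically independent.
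\end{lemma}

\begin{proof}
For $0<i<p$, multiplication by $x_0^{p-i}$ embeds $\bigoplus_lB_{i+pl}$ as an ideal in $\bar S$. So $B$ is finite over $\bar S$. The affine variety $W=Y\setminus D_{x_0}$ is normal and has trivial class group. Hence $B[1/x_0]=\cO(W)[x_0^{\pm1}]$ is factorial. As $x_0$ is prime, $B$ is factorial by Nagata's criterion.

If $x_0,x_1,x_2$ were algebraically dependent, they would satisfy an irreducible homogeneous equation $\varphi=0$. Then $\varphi(x_0,x_1,0)$ would be a product of nonzero linear forms in $x_0,x_1$, divisible in $B$ by the prime $x_2$. So $x_2$ would be proportional to one of these forms, which is false.
\end{proof}

\begin{proposition}\label{derivation}
Suppose that $X$ is not isomorphic to a surface of degree $p$ in $\PP^3$. Then $B$ has a homogeneous $\CC$-derivation $\delta$ of degree $-k$ such that
\begin{enumerate}
\item $\delta(V)=0$, and $\delta(B)$ is not contained in $vB$ for any prime element $v$,
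\item $k\geq 2$, so that $\delta$ is locally nilpotent,
\item $\delta w\neq 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $x_0,\dots,x_3$ are algebraically independent in $B$. Then the forms of degree $pl$ in them fill $\bar S_l$, by Theorem~\ref{ambient}.3. So $Y=\PP^3$ and $X$ is a surface of degree $p$, contrary to the assumption. Hence
\begin{equation}\label{wedge}
dx_0\wedge dx_1\wedge dx_2\wedge dx_3=0.
\end{equation}

Let $\hat Y\rightarrow Y^{\circ}$ be the $\mathbb{G}_m$-torsor associated with $L$. It is a smooth open subset of $\Spec B$, and $\cO(\hat Y)=B$. Since $K_Y\sim-4L$, it carries a nowhere vanishing $4$-form $\Omega$ which is homogeneous of degree $4$. Define derivations $J_0,\dots,J_3$ of $B$, of degree $-1$, by
\[
J_i(h)\,\Omega=dx_0\wedge\dots\wedge\widehat{dx_i}\wedge\dots\wedge dx_3\wedge dh.
\]
They kill $V$ by~(\ref{wedge}), and $J_3\neq 0$ by Lemma~\ref{ufd}. Let $\delta$ be $J_3$ divided by the greatest common divisor of its values on a set of homogeneous generators of $B$. Then (1) holds.

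The derivations of $\Frac B$ which kill $x_0,x_1,x_2$ form a vector space of dimension one over $\Frac B$. So $J_i=b_i\delta$ with $b_i\in\Frac B$. By (1) and factoriality, $b_i\in B_{k-1}$, and $b_3\neq 0$. Contracting~(\ref{wedge}) with the Euler vector field gives $\sum(-1)^ix_iJ_i=0$, that is,
\[
b_0x_0-b_1x_1+b_2x_2-b_3x_3=0.
\]
The $x_i$ are linearly independent, so the $b_i$ are not all constant. This proves (2).

Suppose that $\delta w=0$. Then $\delta$ is tangent to the torsor $\hat X=(w=0)\subset\hat Y$ over $X$. By (1) it restricts to a nonzero vector field of degree $-k$ on $\hat X$. Such a vector field is a section of an extension of $T_X\otimes L^{\otimes(-k)}$ by $L^{\otimes(-k)}$. Neither sheaf has a nonzero section, because $L$ is ample and effective and $H^0(X,T_X)=0$ for a surface of general type. This proves (3).
\end{proof}

\section{Special orbits.}

In this section and the next we assume that $B$ has a derivation $\delta$ as in Proposition~\ref{derivation}. We put
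\[
A=\ker\delta,\qquad m=\deg_{\delta}w\geq 1.
\]
The subring $A$ is graded and contains $V$.

Let $y_0,y_1\in V$ be linearly independent. We use the notation
\[
W=Y\setminus D_{y_0},\qquad B'=\cO(W)=B[1/y_0]_0,\qquad \xi=y_1/y_0\in B'.
\]
The derivation $\delta'=y_0^k\delta$ of $B'$ is locally nilpotent, and its kernel is $A'=A[1/y_0]_0$. The field $\KK=\Frac A'$ is the degree zero part of $\Frac A$. It does not depend on $y_0$, and it has transcendence degree two over $\CC$.

The next proposition is where the topology of $\PP^3$ enters. Its proof is the one by which Serre showed that a Runge domain in $\CC^n$ has no complex cohomology in degree $n$~\cite{Se55}. Compare also the results of~\cite{Ma91} on normal degenerations of $\PP^2$.

\begin{proposition}\label{runge}
For general $\lambda\in\CC$, the fiber $U_{\lambda}=(\xi=\lambda)\subset W$ is a smooth irreducible affine surface, and $H^2(U_{\lambda},\CC)=0$.
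\end{proposition}

\begin{proof}
It is irreducible because $y_1-\lambda y_0$ is prime. For general $\lambda$ it misses the finitely many singular points of $W$, and $\xi$ is smooth along it.

By Theorem~\ref{ambient}.2, $\xi=y_1y_0^{p-1}/y_0^p$ is a regular function on the affine open subset $(y_0^p\neq 0)$ of $\cY$. This open set has special fiber $W$ and generic fiber $\AAA^3_{K'}$. Let $\mathcal{U}$ be its closed subscheme $\xi=\lambda$. We spread $\mathcal{U}$ out over a smooth affine pointed curve $(T',0)$ with local ring $O'$. After shrinking $T'$ we get an affine morphism $\mathcal{U}\rightarrow T'$ with fiber $U_{\lambda}$ over $0$ and fiber $\AAA^2$ over every other point. It is smooth along $U_{\lambda}$.

Let $\gamma$ be a piecewise smooth $2$-cycle in $U_{\lambda}$. Its support is compact and $\mathcal{U}\rightarrow T'$ is a submersion near it. So $\gamma$ moves in a smooth family of cycles $\gamma_s\subset\mathcal{U}_s$, for $s$ near $0$. Let $\eta$ be an algebraic $2$-form on $U_{\lambda}$. It is a sum of forms $a\,db\wedge dc$ with $a,b,c$ regular functions, so it is the restriction of an algebraic $2$-form $\tilde\eta$ on $\mathcal{U}$. For $s\neq 0$ the restriction of $\tilde\eta$ to $\mathcal{U}_s\cong\CC^2$ is exact. Therefore
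\[
\int_{\gamma}\eta=\lim_{s\rightarrow 0}\int_{\gamma_s}\tilde\eta=0.
\]
By~\cite{Gro66}, every class in $H^2(U_{\lambda},\CC)$ is represented by an algebraic $2$-form. So this group is zero.
\end{proof}

\begin{lemma}\label{euler}
Let $q\colon U\rightarrow\Gamma$ be a surjective morphism from a smooth irreducible affine surface to a smooth affine curve, with general fiber $\AAA^1$. If $H^2(U,\CC)=0$, then every fiber of $q$ is irreducible.
\end{lemma}

\begin{proof}
Let $n_y$ be the number of components of the fiber over $y$. By Theorem~\ref{fibers}, the topological Euler characteristics satisfy $\chi(U)=\chi(\Gamma)+\sum_y(n_y-1)$. Since $U$ and $\Gamma$ are affine, $\chi(U)=1-b_1(U)$ and $\chi(\Gamma)=1-b_1(\Gamma)$. The general fiber of $q$ is connected, so $\pi_1(U)\rightarrow\pi_1(\Gamma)$ is onto and $b_1(U)\geq b_1(\Gamma)$. Hence $\sum_y(n_y-1)\leq 0$.
\end{proof}

Now let $v$ be a homogeneous prime element of $B$ which lies in $A$. Nonzero elements of $V$ are prime, so $V\cap vB$ has dimension at most one. We may therefore choose $y_0,y_1$ so that no nonzero linear combination of them is divisible by $v$. We then say that $y_0,y_1$ are \emph{adapted} to $v$. For such a choice, $D_v$ meets $W$ and $\xi$ is not constant on it.

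Put $v'=v/y_0^{\deg v}$ and $F=\CC(\xi)$. Let $A'_F$ and $B'_F$ be the localizations of $A'$ and $B'$ at the nonzero elements of $\CC[\xi]$. By Proposition~\ref{lnd}, $A'_F=B'_F\cap\KK$. By Theorem~\ref{zariski}, $A'_F$ is a normal $F$-algebra of finite type and dimension one. The ideal $v'B'_F$ is prime and meets $A'_F$ in $v'A'_F$. So
\[
\kappa_v=A'_F/v'A'_F
\]
is a finite field extension of $F$. It follows that $\ord_{D_v}$ restricts to a discrete valuation of $\KK$ with uniformizer $v'$ and residue field $\kappa_v$.

\begin{proposition}\label{line}
If $y_0,y_1$ are adapted to $v$, then $B'_F/v'B'_F$ is a polynomial ring $\kappa_v[\tau]$, on which $\delta'$ acts as $d/d\tau$.
\end{proposition}

\begin{proof}
The ring $B'_F/v'B'_F$ is a domain of finite type and dimension one over $\kappa_v$. The derivation that $\delta'$ induces on it is locally nilpotent, and it is nonzero by Proposition~\ref{derivation}.1. By Proposition~\ref{lnd} its kernel is algebraic over $\kappa_v$, and so is a finite field extension $\kappa'$ of $\kappa_v$. By the same proposition, $B'_F/v'B'_F=\kappa'[\tau]$ with $\delta'\tau=1$. Put $n=[\kappa':\kappa_v]$. We have to show that $n=1$.

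The morphism $\Spec B'_F\rightarrow\Spec A'_F$ is a trivial $\AAA^1$-bundle over a dense open set. Its geometric fiber over the point $v'=0$ consists of $n$ disjoint lines. Both schemes are of finite type over $F$, so this situation spreads out over an open subset of the $\xi$-line. For general $\lambda$ we obtain a morphism from $U_{\lambda}$ to a smooth affine curve, with general fiber $\AAA^1$ and with a fiber that has $n$ components. We replace the curve by the image of the morphism. Then $n=1$ by Proposition~\ref{runge} and Lemma~\ref{euler}.
\end{proof}

\section{Base points and the proof of the main theorem.}

We begin with a statement about rational maps from a polarized surface of prime degree. It is independent of the previous sections.

\begin{lemma}\label{lattice}
Let $X'$, $\tilde X$ and $Z$ be smooth projective surfaces. Let $\sigma\colon\tilde X\rightarrow X'$ be a birational morphism and $\pi\colon\tilde X\rightarrow Z$ a surjective morphism. Let $L$ be an ample divisor on $X'$ such that $L^2=p$ is prime. Suppose that $\Pic(Z)$ is generated by divisors $H,C_1,\dots,C_n$ such that
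\begin{enumerate}
\item $H$ is nef, $H^2\geq 2$ and $\sigma_*\pi^*H\sim L$,
\item $\sigma_*\pi^*C_i=0$ for all $i$.
\end{enumerate}
Then $L\cdot\sigma_*\pi^*(\pi_*E)=0$ for every $\sigma$-exceptional curve $E$.
\end{lemma}

\begin{proof}
Put $\mu=\deg\pi$ and $N=\pi_*\sigma^*L$. For a divisor $D$ on $Z$ the projection formula gives
\[
N\cdot D=L\cdot\sigma_*\pi^*D.
\]
Hence $N$ is nef, $N\cdot H=p$ and $N\cdot C_i=0$. In particular $N\cdot D\in p\ZZ$ for all $D$. Write $N\sim rH+\sum c_iC_i$ with $r,c_i\in\ZZ$. Then $N^2=rp$, so $r\geq 0$. Also $\sigma_*\pi^*N\sim rL$, so
\[
\pi^*N\sim r\sigma^*L-\Delta
\]
for an integral $\sigma$-exceptional divisor $\Delta$. For every $\sigma$-exceptional curve $E$,
\begin{equation}\label{divisible}
\Delta\cdot E=-N\cdot\pi_*E\in p\ZZ.
\end{equation}
Since $\sigma$ is a composition of blow-ups of smooth points, the lattice spanned by its exceptional curves is negative definite and unimodular. So~(\ref{divisible}) gives $\Delta=p\Delta_0$ with $\Delta_0$ integral. Computing $(\pi^*N)^2$ in two ways we find $\mu rp=r^2p+p^2\Delta_0^2$, that is,
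\begin{equation}\label{key}
r(r-\mu)=-p\,\Delta_0^2\geq 0.
\end{equation}

If $r=0$, then $\Delta_0=0$ and $N$ is numerically trivial, contrary to $N\cdot H=p$. So $r>0$, and $r\geq\mu$ by~(\ref{key}). The Hodge index theorem gives
\[
2rp\leq N^2\,H^2\leq(N\cdot H)^2=p^2.
\]
Thus $0<r<p$ and $0\leq r-\mu<p$. The prime $p$ divides $r(r-\mu)$, so $r=\mu$. Then $\Delta=0$ by~(\ref{key}), and $N\cdot\pi_*E=0$ by~(\ref{divisible}).
\end{proof}

We return to the derivation $\delta$.

\begin{theorem}\label{constant}
The element $\delta^mw$ is a nonzero constant. In particular $p=mk$.
\end{theorem}

\begin{proof}
In this proof $v$ always denotes a homogeneous prime element of $B$ which lies in $A$. We do not know in advance that $A$ is finitely generated, so we work with a model of the field $\KK$ instead of $\Proj A$.

\textbf{Step 1.} \emph{The surface $Z$.} Let $Z$ be a smooth projective surface with function field $\KK$, and let $\phi\colon Y\dashrightarrow Z$ be the induced map. By Proposition~\ref{lnd}.1, a prime divisor of $Y$ whose equation is not in $A$ induces the trivial valuation on $\KK$, so it dominates $Z$. We saw in section 5 that each $D_v$ induces a discrete valuation of $\KK$ whose residue field $\kappa_v$ has transcendence degree one. Such a valuation is the valuation of a curve after finitely many blow-ups of $Z$. Only finitely many divisors of $Y$ are mapped to points by $\phi$. So after blowing up $Z$ we may assume that every $D_v$ dominates a curve $\Sigma_v\subset Z$. Distinct divisors $D_v$ give distinct curves, as one sees from the functions $v/y^{\deg v}$ with $y\in V$ general.

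The ratios $x_i/x_0$ lie in $\KK$. After further blow-ups we may assume that $(x_0:\dots:x_3)$ is a morphism $Z\rightarrow\PP^3$. Let $H$ be the pullback of a plane. The image of $Z$ is a surface by Lemma~\ref{ufd}, and it is not a plane. So $H$ is nef and $H^2\geq 2$.

Let $C_1,\dots,C_n$ be the irreducible curves on $Z$ which are not of the form $\Sigma_v$. There are finitely many of them. Indeed, $\phi$ is flat on a dense open subset of $Y$, and any curve which meets the image of this open set is dominated by a divisor. Modulo the subgroup of $\Pic(Z)$ generated by the $C_i$ we have
\begin{equation}\label{classes}
\Sigma_{x_0}\equiv H,\qquad \Sigma_v\equiv(\deg v)H.
\end{equation}
The first relation holds because the section $x_0$ of $\cO_Z(H)$ vanishes along $\Sigma_v$ to order $\ord_{D_v}(x_0)-\min_i\ord_{D_v}(x_i)=\ord_{D_v}(x_0)$. The second comes from the divisor of $v/x_0^{\deg v}$. So $H,C_1,\dots,C_n$ generate $\Pic(Z)$.

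Let $Y^{\natural}\subset Y^{\circ}$ be the open set where $\phi$ is defined and takes its values outside $\bigcup C_i$. No divisor of $Y$ is mapped into $\bigcup C_i$, so $\dim(Y\setminus Y^{\natural})\leq 1$. On $Y^{\natural}$ we have $\phi^*\Sigma_{x_0}=D_{x_0}$, and hence $\phi^*H\sim L$.

\textbf{Step 2.} \emph{The surface $X'$.} The sections $x_0$ and $x_1$ cut out two distinct irreducible curves on $X$, because $\Pic(X)=\ZZ L$. So the linear system on $Y$ spanned by $w,x_0^p,x_1^p$ has finite base locus. Let
\[
w'=w+\lambda_0x_0^p+\lambda_1x_1^p
\]
be a general member, and let $X'$ be its divisor. Like $X$, it is a smooth irreducible surface contained in $Y^{\circ}$, and $L|_{X'}$ is ample with self-intersection $p$. Moreover $X'\setminus Y^{\natural}$ is finite. We have $\delta w'=\delta w$. By Proposition~\ref{lnd}, $B'\otimes_{A'}\KK$ is a polynomial ring $\KK[z]$, in which $w'/y_0^p$ has degree $m$. So $\phi$ restricts to a dominant map $X'\dashrightarrow Z$ of degree $m$.

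Resolve this map by blow-ups $\sigma\colon\tilde X\rightarrow X'$, and let $\pi\colon\tilde X\rightarrow Z$ be the resulting morphism. Every curve on $X'$ meets $Y^{\natural}$. Therefore $\sigma_*\pi^*C_i=0$ and $\sigma_*\pi^*H\sim L|_{X'}$. So Lemma~\ref{lattice} applies. By~(\ref{classes}),
\[
L\cdot\sigma_*\pi^*\Sigma_v=p\deg v\neq 0.
\]
We conclude that \emph{no $\sigma$-exceptional curve dominates any of the curves $\Sigma_v$.}

\textbf{Step 3.} \emph{The leading coefficient of $w$.} Fix $v$ and choose $y_0,y_1$ adapted to it. We use the notation of section 5 and put $w''=w'/y_0^p\in B'$. The function $v'$ is a uniformizer along $\Sigma_v$, and $\CC(\Sigma_v)=\kappa_v$. The morphism $\pi$ is finite and flat of degree $m$ over the generic point of $\Sigma_v$. By Step 2 this gives
\begin{equation}\label{degree}
m=\sum_{\Gamma}\ord_{\Gamma}(v')\,[\CC(\Gamma):\kappa_v],
\end{equation}
where $\Gamma$ runs over the curves on $X'$ which dominate $\Sigma_v$.

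On $Y^{\natural}$ the preimages of $\Sigma_v$ and $\Sigma_{y_0}$ are $D_v$ and $D_{y_0}$, and $\xi$ is not constant on $\Sigma_v$. So the curves $\Gamma$ in~(\ref{degree}) are exactly the components of $X'\cap D_v$ which meet $W$ and on which $\xi$ is not constant. Their generic points are the maximal ideals of $B'_F/(v',w'')$, and $\ord_{\Gamma}(v')$ is the length of this ring at the corresponding point. Hence~(\ref{degree}) says that
\[
\dim_{\kappa_v}B'_F/(v',w'')=m.
\]
By Proposition~\ref{line}, the class of $w''$ in $B'_F/v'B'_F=\kappa_v[\tau]$ is then a polynomial of degree $m$, and $(\delta')^mw''\notin v'B'_F$. This means that $v$ does not divide $\delta^mw$.

Now $\delta^mw$ is a nonzero homogeneous element of $A$, of degree $p-mk$. Its prime factors in $B$ are homogeneous, and they lie in $A$ by Proposition~\ref{lnd}.1. We have just shown that there are none. So $\delta^mw$ is constant.
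\end{proof}

\begin{corollary}\label{local}
In Setting~\ref{setting}, $X$ is isomorphic to a surface of degree $p$ in $\PP^3$.
\end{corollary}

\begin{proof}
Suppose not. Then Proposition~\ref{derivation} provides $\delta$, and $p=mk$ by Theorem~\ref{constant}. Since $p$ is prime and $k\geq 2$, we have $k=p$ and $m=1$. So $\delta$ has degree $-p$ and $\delta w$ is a nonzero constant. The restriction of $(\delta w)^{-1}\delta$ to the Veronese subring $\bar S$ contradicts Theorem~\ref{ambient}.4.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $p=2$ or $3$, every fiber of $f$ has $p_g=0$ and Picard number $b_2>1$, so there is nothing to prove. Let $p\geq 5$, and let $X=f^{-1}(0)$ be a fiber with Picard number one.

Any two points of $T$ lie on an irreducible curve, so we may assume that $T$ is a smooth connected curve. Every small deformation of a smooth surface of degree $p\geq 5$ in $\PP^3$ is again such a surface~\cite{KS58}. Hence uncountably many fibers of $f$ are surfaces of degree $p$ in $\PP^3$. The embeddings of the fibers of $f$ as surfaces of degree $p$ are parametrized by an open subscheme of $\mathrm{Hom}_T(\cX,\PP^3\times T)$, which has countably many components of finite type over $T$. One of these dominates $T$. So over a finite extension of $\CC(T)$ the generic fiber of $f$ is a surface of degree $p$ in $\PP^3$. We normalize $T$ in this extension and localize at a point over $0$. This puts us in Setting~\ref{setting}, and the theorem follows from Corollary~\ref{local}.
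\end{proof}

\section{Examples.}

The two examples below are known. They show that both hypotheses of Theorem~\ref{main} are needed, and where the proof breaks down without them.

\begin{example}
Mori's limits of composite degree~\cite{Mo75} can have Picard number one. Let $k\geq 4$ and $m\geq 2$. Let $Q=(q=0)\subset\PP^3$ be a smooth surface of degree $k$ whose Picard group is generated by $\cO_Q(1)$. Let $x_0,\dots,x_3,z$ be the coordinates of $\PP(1,1,1,1,k)$, and let $h(x,z)$ be a very general form of degree $km$. The equations
\[
q(x)=tz,\qquad h(x,z)=0
\]
define a smooth family near $t=0$. For $t\neq 0$ the fiber is a surface of degree $km$ in $\PP^3$.

The special fiber $X$ is a very general member of the very ample system $|\cO_Y(km)|$ on the cone $Y=(q=0)$. We have $\Cl(Y)=\ZZ\,\cO_Y(1)$, and $\omega_Y(km)=\cO_Y(km-4)$ is globally generated. Under these conditions the Noether--Lefschetz theorem of~\cite{RS09} says that $\Cl(Y)\rightarrow\Pic(X)$ is an isomorphism. So $X$ has Picard number one. It is not a surface of degree $km$ in $\PP^3$, since $|\cO_X(1)|$ maps it onto $Q$ with degree $m$.

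The Cox ring of $Y$ is $\CC[x,z]/(q)$, and the derivation of section 4 is $\partial/\partial z$. The factorization of the degree that appears in Theorem~\ref{constant} is $km$.
\end{example}

\begin{example}
Horikawa~\cite{Ho75} showed that quintic surfaces have smooth limits $X$ whose canonical system has a base point and maps $X$ with degree two onto a quadric cone. Explicit equations are given in~\cite{Gr85}. Here $L=K_X$, and three linearly independent sections of $L$ satisfy $x_0x_2=x_1^2$. So $|L|$ has reducible members. As $L^2=5$, this implies that $X$ has Picard number at least two. The relation $x_0x_2=x_1^2$ is of the kind excluded by Lemma~\ref{ufd}.
\end{example}

\begin{thebibliography}{DeV22}
\bibitem[DeV22]{DeV22} K. DeVleming, \textit{Moduli of surfaces in $\PP^3$}, Compos. Math. 158, 2022, 1329--1374.
\bibitem[DLT26]{DLT26} K. DeVleming, J. Li, S. Torres, \textit{Weighted projective degenerations of $\PP^n$}, arXiv:2606.21660, 2026.
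\bibitem[DS24]{DS24} K. DeVleming, D. Stapleton, \textit{Smooth limits of plane curves of prime degree and Markov numbers}, J. \'Ec. polytech. Math. 11, 2024; arXiv:2208.10595.
\bibitem[EGA]{EGA} A. Grothendieck, \textit{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, seconde partie}, Publ. Math. IH\'ES 24, 1965.
\bibitem[Fre17]{Fre17} G. Freudenburg, \textit{Algebraic Theory of Locally Nilpotent Derivations}, second edition, Encyclopaedia of Mathematical Sciences 136, Springer, 2017.
\bibitem[Gr85]{Gr85} E. Griffin, \textit{Families of quintic surfaces and curves}, Compositio Math. 55, 1985, 33--62.
\bibitem[Gro66]{Gro66} A. Grothendieck, \textit{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 29, 1966, 95--103.
\bibitem[Ha04]{Ha04} P. Hacking, \textit{Compact moduli of plane curves}, Duke Math. J. 124, 2004, 213--257.
\bibitem[Ho75]{Ho75} E. Horikawa, \textit{On deformations of quintic surfaces}, Invent. Math. 31, 1975, 43--85.
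\bibitem[KS58]{KS58} K. Kodaira, D. C. Spencer, \textit{On deformations of complex analytic structures II}, Ann. of Math. 67, 1958, 403--466.
\bibitem[La75]{La75} S. Langton, \textit{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101, 1975, 88--110.
\bibitem[Ma91]{Ma91} M. Manetti, \textit{Normal degenerations of the complex projective plane}, J. Reine Angew. Math. 419, 1991, 89--118.
\bibitem[Mi01]{Mi01} M. Miyanishi, \textit{Open Algebraic Surfaces}, CRM Monograph Series 12, American Mathematical Society, 2001.
\bibitem[Mo75]{Mo75} S. Mori, \textit{On a generalization of complete intersections}, J. Math. Kyoto Univ. 15, 1975, 619--646.
\bibitem[OS20]{OS20} J. C. Ottem, S. Schreieder, \textit{On deformations of quintic and septic hypersurfaces}, J. Math. Pures Appl. 135, 2020, 140--158.
\bibitem[Pi74]{Pi74} H. Pinkham, \textit{Deformations of algebraic varieties with $\mathbb{G}_m$ action}, Ast\'erisque 20, 1974.
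\bibitem[RS09]{RS09} G. V. Ravindra, V. Srinivas, \textit{The Noether--Lefschetz theorem for the divisor class group}, J. Algebra 322, 2009, 3373--3391.
\bibitem[Se55]{Se55} J.-P. Serre, \textit{Une propri\'et\'e topologique des domaines de Runge}, Proc. Amer. Math. Soc. 6, 1955, 133--134.
\bibitem[Za54]{Za54} O. Zariski, \textit{Interpr\'etations alg\'ebrico-g\'eom\'etriques du quatorzi\`eme probl\`eme de Hilbert}, Bull. Sci. Math. 78, 1954, 155--168.
\end{thebibliography}

\end{document}
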